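\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\eps{\varepsilon}
\def\RR{\mathbb R}
\def\Pb{\mathbf P}
\def\Ex{\mathbf E}
\def\1{\mathbf 1}
\def\mcN{\mathcal N}
\def\tO{\widetilde O}
\def\cd{\mathfrak c}
\def\Var{\mathop{\rm Var}\nolimits}
\def\supp{\mathop{\rm supp}}

\begin{document}

\title{Exponential weights in sparse regression:\\ polynomial-time sampling from $k\log(d/k)$ observations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the computation of exponential weights over sparsity patterns in linear regression with Gaussian design, $d$ covariates and a Gaussian spike-and-slab prior of expected sparsity $k$. We prove that, at every noise level, the posterior can be sampled in polynomial time with inverse polynomial error in total variation as soon as the sample size exceeds $(\sqrt{2/(\pi e)}+\eps)\,k\log(d/k)$, provided that $k=o(d)$ and $k$ exceeds a power of $\log d$. The best previous bound was $k^{3/2}\log^2d+k\log^3d$, and it was open whether order $k\log d$ suffices. We also show that, for algorithms stable under perturbations of the response, the constant $\sqrt{2/(\pi e)}\approx0.484$ cannot be lowered.
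\end{abstract}

\section{Introduction}

Averaging over all sparsity patterns with exponential weights yields optimal risk bounds in high-dimensional regression \cite{LB,DT,RT}. Dalalyan, Ingster and Tsybakov \cite{DIT} applied this method to the compound functional model, which contains sparse linear, additive and polynomial regression. Their average has exponentially many terms. They left open the question of tractability, and in particular whether a Markov chain can approximate the average quickly.

The difficulty is already present in sparse linear regression. There the natural exponential weights form a spike-and-slab posterior, the standard tool for quantifying uncertainty in variable selection. A vector with $k$ non-zero entries out of $d$ can be estimated in polynomial time from order $k\log(d/k)$ observations, but the known samplers need a higher power of $k$. This paper closes the gap for Gaussian designs and finds the constant at which the problem changes its nature.

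\subsection{Notation}

We write $|\cdot|$, $|\cdot|_1$ and $|\cdot|_\infty$ for the Euclidean, $\ell_1$ and sup norms, and $\|\cdot\|_F$ for the Frobenius norm. The sample size is $n$ and the target accuracy is $\delta\in(0,1/8]$. We set
\[
\ell=\log(dn/\delta),\qquad \eta=e^{-10\ell},\qquad \alpha_*=\sqrt{2/(\pi e)} .
\]
Positive constants $C,c$ depend only on the parameters $\eps,\kappa$ of the theorems. The symbol $\tO(x)$ stands for a quantity of norm at most $\ell^Cx$, and $o(1)$ refers to $\ell\to\infty$. Our hypothesis $n\ge\ell^{C_0}$, with $C_0$ large, forces $\ell$ to be large. An event is \emph{likely} if its complement has probability $\tO(\eta)$.

We often use Markov's inequality in the following form, also conditionally. If a random element has density $p$, and $q\ge0$ has integral at most $K$, then
\begin{equation}\label{markov}
\Pb(q\le Kp/\eta)\ge1-\eta .
\end{equation}
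As in \cite{K25}, real arithmetic, one-dimensional integration and one-dimensional sampling have unit cost.

\subsection{Sparse regression and exponential weights}

We observe $Y=(X,y)$, where
\[
y=X\theta+\sigma\xi .
\]
The entries of $X\in\RR^{n\times d}$ and $\xi\in\RR^n$ are independent standard Gaussian, and $\sigma>0$ is known. The vector $\theta$ is drawn independently from a known product prior $\pi$. Our main example is the \emph{spike-and-slab prior}
\begin{equation}\label{prior}
\pi=\big((1-k/d)\,\delta_0+(k/d)\,\mcN(0,1)\big)^{\otimes d},\qquad 1\le k<d .
\end{equation}
The exponential weights and the corresponding aggregate are
\[
\mu_Y(d\theta)\propto e^{-|y-X\theta|^2/(2\sigma^2)}\pi(d\theta),\qquad \widehat\theta=\int\theta\,\mu_Y(d\theta).
\]
A \emph{sampler with error $\delta$} is a randomized algorithm such that the total variation distance between $\mu_Y$ and the law of its output given $Y$ has expectation at most $\delta$. Averaging independent outputs approximates $\widehat\theta$ and the inclusion probabilities of the covariates.

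The prior enters the results through a simpler model. Let $B$ be a Brownian motion in $\RR^d$ independent of $\theta$. Given $T\theta+B(T)$, the law of $\theta$ is a product measure. Denote its diagonal covariance matrix by $W(T)$, and put
\[
M(T)=\Ex\,{\rm tr}\,W(T),\qquad I(T)=\frac12\int_0^TM(u)\,du .
\]
Then $M'(T)=-\Ex\|W(T)\|_F^2$, and $I(T)$ is the mutual information between $\theta$ and $T\theta+B(T)$; see \cite{GWSV}.

\section{Overview of the results and relation to the previous work}

Our main result, Theorem~\ref{thm:1}, gives a polynomial-time sampler for the prior (\ref{prior}) at every noise level whenever
\begin{equation}\label{size}
n\ \ge\ (\alpha_*+\eps)\,k\log(d/k)+C_0k+\ell^{C_0},\qquad C_0=C_0(\eps).
\end{equation}
For comparison, exact recovery by $\ell_1$ minimization needs $(2+o(1))k\log(d/k)$ observations as $k/d\to0$, even without noise \cite{DoTa}. Theorem~\ref{thm:3} shows that below $\alpha_*$ the Bayes risk jumps at some noise level, and that no stable algorithm approximates $\widehat\theta$ at that level.

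\begin{description}
\item[\bf Sparse posteriors.] Yang, Wainwright and Jordan \cite{YWJ} proved rapid mixing under conditions that make the posterior concentrate on one pattern. Kumar, Sarkar, Tian and Zhu handled all noise levels, first with order $k^3\log^3d$ observations \cite{K25} and then with order $k^{3/2}\log^2d+k\log^3d$ \cite{K26}. They asked where the threshold lies, and whether order $k\log d$ suffices. Condition (\ref{size}) answers the latter question positively as soon as $k$ exceeds a power of $\ell$.

\item[\bf Proportional regime.] For $n\asymp d$, Montanari and Wu obtained guarantees in normalized Wasserstein distance \cite{MW2}, and in total variation when $n/d$ is large enough \cite{MW3}. Samplers with small total variation error were recently found for the Sherrington--Kirkpatrick model at high temperature and for $\mathbb Z_2$ synchronization; see, for example, \cite{LSS,DHMR,Li}.

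\item[\bf Message passing.] Approximate message passing (AMP) and its state evolution \cite{DMM,BM} describe the error of a point estimator to first order. Takeuchi \cite{Tak} treats sublinear sparsity. The constant $\alpha_*$ is the value above which state evolution is a contraction at all noise levels.
\end{description}

Our route is to compute the marginal density of the data, or \emph{evidence}, within a factor $e^{O(\ell)}$. First-order information only gives a factor $e^{o(n)}$. Sparsity adds an obstacle: coordinates near the detection threshold have posterior variance of order $\log(d/k)$ times the noise variance. Fluctuations are therefore larger by logarithmic factors, and bounding them directly would give a superpolynomial running time. We explore $X$ in $O(\ell)$ rounds. In the first $O(\log\ell)$ rounds we guess the fluctuations by enumeration. In the later rounds a hypercontractive inequality shows that they cost only a constant factor each.

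Several ingredients are borrowed. Conditioning on matrix-vector products comes from \cite{B14,BM}, its orthogonalized form from \cite{MW1}, and the conditional second moment method from \cite{B19}. Appendix~\ref{app:overlap} uses an area argument in the spirit of \cite{RP}. The final Markov chain is that of Sinclair and Jerrum \cite{SJ}, which was studied under average-case errors in \cite{Roh}. For very small noise we follow the plan of \cite{K25,K26}, with an additional truncation of the amplitudes. Obstructions to stable samplers were introduced in \cite{EMS}, and sharp transitions were used for lower bounds in \cite{GMZ}.

\section{The sampler and upper bounds on the sample size}

After multiplying $y$ and $\theta$ by $\sqrt n/\sigma$, we may assume that $\sigma^2=n$. We first consider product priors such that
\begin{equation}\label{A}
|\theta|_\infty\le R=\ell^\kappa,\qquad \max\{TM(T),\,T^2|M'(T)|\}\le(1-\eps)n\quad\text{for }0<T\le n .
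\end{equation}
The map $F(s)=n+M(n/s)$ is then a $(1-\eps)$-contraction of $[n,\infty)$, and its fixed point $s_*$ lies in $[n,n/\eps]$. We may assume that $\pi$ is centered, by subtracting $X\Ex\theta$ from $y$ and increasing $\kappa$. We may also assume that $d\ge n$, by appending columns with zero coefficients. Put
\[
\tau=\ell^{-C_1},\qquad\gamma=\ell^{-C_2},\qquad t_0=\lceil C_3\log\ell\rceil,\qquad t=\lceil10\ell/\eps\rceil .
\]
The constants are chosen large in the order $C_1,C_2,C_3,C_0$. Outside Appendix~\ref{app:overlap} and bounds on probabilities, the exponents hidden in $\tO$ do not depend on them. Thus $\tO(\tau)$ and $\tO(\gamma)$ are $o(1)$. The sampler is built in two steps.

\begin{description}
\item[\bf Approximating the evidence.] Draw independent standard Gaussian vectors $\omega=(\omega_1,\dots,\omega_t)$ in $\RR^d$. Start from $P_0=0$, $c_0=|y|$ and $u_1=y/c_0$. In round $r=1,\dots,t$, compute
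\[
w_r=(I_d-P_{r-1})X^\top u_r+P_{r-1}\omega_r .
\]
Then choose a unit vector $v_r$ orthogonal to $v_1,\dots,v_{r-1}$, as specified below, and let $P_r$ be the projector onto the span of $v_1,\dots,v_r$. If $r<t$, write the component of $Xv_r$ orthogonal to $u_1,\dots,u_r$ as $-c_ru_{r+1}$, with $c_r\ge0$ and $|u_{r+1}|=1$. We call $H=(c_0,w_1,c_1,\dots,c_{t-1},w_t)$ the \emph{transcript}.

We interpret $H$ through a \emph{surrogate model}, in which $\theta\sim\pi$ and, given $\theta$ and the past,
\begin{equation}\label{sur}
c_r^2\sim\frac{\hat s_r}{\hat s_{r-1}}\chi^2_{n-r},\qquad w_{r+1}\sim\mcN\big(\hat a_{r+1}(\theta-\hat z_r),I_d\big),\qquad \hat a_{r+1}=\frac{c_r\hat b_r}{\hat s_r}.
\end{equation}
Here $\hat s_{-1}=\hat b_0=1$, $\hat z_0=0$, and $\hat s_r=\max(\hat s_{r-1}-\hat b_r^2,n/2)$ for $r\ge1$. The surrogate posterior after round $r$ is the product measure
\[
\pi_r(d\theta)\propto\exp\Big\{-\frac12\sum_{j\le r}|w_j-\hat a_j(\theta-\hat z_{j-1})|^2\Big\}\pi(d\theta).
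\]
Let $m_r$ and $W_r$ be its mean and covariance. We choose $v_r$, by a fixed rule, so that $P_rm_r=m_r$.

The remaining parameters depend on a \emph{code} $\cd=(\hat s_0,j_1,\dots,j_{t_0-1})$:
\[
\begin{array}{lll}
\hat b_r=\tau(\lfloor v_r\cdot m_r/\tau\rfloor+j_r),&\quad\hat z_r=\sum_{i=1}^r\hat b_iv_i&\quad\text{if }1\le r<t_0,\\[2pt]
\hat b_r=v_r\cdot m_r,&\quad\hat z_r=m_r&\quad\text{if }r\ge t_0 .
\end{array}
\]
We list all codes with $\hat s_0\in\tau\mathbb Z\cap[n/2,n+dR^2]$ and integers $|j_r|\le\tau^{-2}$. There are at most $e^{C\ell}$ of them. For each code, let $q_\cd(H)$ be the surrogate density of its transcript, and let $p_0(H)$ be the true density of this transcript when $\theta=0$. Both are explicit, the latter by Lemma~\ref{lem:1}. Define
\[
q(Y,\omega)=\text{average over the list of}\quad p(Y|\theta=0)\,q_\cd(H)/p_0(H).
\]
This function is computable in polynomial time. It is a probability density with respect to the product of the law of $(X,\omega)$ and Lebesgue measure in $y$. The evidence $p(Y)$ is understood with respect to the same measure.

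\item[\bf Walking on the tree of prefixes.] For $z\in\RR^j$ with $0\le j<d$, let $q(z)$ be the above approximation for the response $y-X(z,0)$ and the prior whose first $j$ factors are replaced by $\delta_0$. For $j=d$, put $q(z)=p(Y|z)$. Start at the empty prefix $\varnothing$. With probability $1/2$ each, propose to delete the last coordinate or to append a coordinate drawn from its prior. Accept a feasible proposal $z\to z'$ with probability $\min\{1,q(z')/q(z)\}$. Stop after a geometric number of steps with mean $N$. Output the state if it has length $d$, and restart otherwise.
\end{description}

\begin{theorem}\label{thm:1}
For every $\eps\in(0,1)$ there are constants $C_0,C$ with the following property. If (\ref{size}) holds, then for every $\sigma>0$ the posterior under the prior (\ref{prior}) has a sampler with error $\delta$ and running time $(dn/\delta)^C$.
\end{theorem}

We deduce this from a result on general priors, in which the ratio $d/n$ is not restricted.

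\begin{theorem}\label{thm:2}
Let $\eps\in(0,1)$ and $\kappa>0$. If $\sigma^2=n$, (\ref{A}) holds and $n\ge\ell^{C_0}$, then the above procedure, with a suitable $N$, is a sampler with error $\delta$ and running time $(dn/\delta)^C$.
\end{theorem}

The main step is the following bound.

\begin{proposition}\label{prop}
Under the assumptions of Theorem~\ref{thm:2}, $p(Y)\le e^{C\ell}q(Y,\omega)$ with probability at least $1-e^{-8\ell}$.
\end{proposition}

\begin{proof}
We use four lemmas, which are proved in the appendix. The true counterparts of the surrogate parameters are
\[
\phi_r=(I_d-P_r)\theta,\qquad s_r=n+|\phi_r|^2,\qquad b_r=v_r\cdot\theta,\qquad a_{r+1}=c_rb_r/s_r,
\]
with $s_{-1}=b_0=1$. Let $\widetilde X$ consist of the rows $u^\top X$, where $u$ runs over an orthonormal basis of the complement of $u_1,\dots,u_t$.

\begin{lemma}\label{lem:1}
Suppose that each $v_r$ is a function of $\theta$ and of the past of the transcript. Given $\theta$ and the past,
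\[
c_r^2\sim\frac{s_r}{s_{r-1}}\chi^2_{n-r},\qquad w_{r+1}\sim\mcN\big(a_{r+1}\phi_r,\,I_d-\phi_r\phi_r^\top/s_r\big).
\]
Given $(\theta,H)$, the rows of $\widetilde X$ are independent $\mcN(0,I_d-P_{t-1}-\phi_{t-1}\phi_{t-1}^\top/s_{t-1})$. Given $H$, $\widetilde X$ and the $v_r$, the law of $(Y,\omega)$ does not depend on $\theta$. If $L_\theta$ is the density of $\widetilde X$ relative to its law for $\theta=0$, then, with primes referring to $\theta'$,
\begin{equation}\label{LL}
\Ex_0[L_\theta L_{\theta'}]=\Big(1-\frac{(\phi_{t-1}\cdot\phi'_{t-1})^2}{s_{t-1}s'_{t-1}}\Big)^{-(n-t)/2}.
\end{equation}
\end{lemma}

Suppose that we shift the mean of $w_{r+1}$ by $D$ and replace its covariance by $I_d$, or that we multiply the scale of $c_r^2$ by $1+x$, where $|x|\le1/2$. By Gaussian and chi-square tail bounds, it is likely that the log-likelihood of that observation decreases by at most
\begin{equation}\label{comp}
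\tfrac12\log(s_r/n)+C(|D|^2+|D|\sqrt\ell),\qquad\text{respectively}\qquad C(nx^2+|x|\sqrt{n\ell}).
\end{equation}

From now on $\cd$ is the \emph{correct code}, for which $\hat s_0=\tau\lfloor s_0/\tau\rfloor$ and $\hat b_r=\tau\lfloor b_r/\tau\rfloor$, $1\le r<t_0$. It is a random variable. For $t_0\le r<t$, let $\mu_r$ be the true law of $\theta$ given $\cd$ and the transcript up to $c_r$. Let $\mu_t$ be its law given $(\cd,H)$, and $\mu$ its law given $(\cd,Y,\omega)$.

\begin{lemma}\label{lem:2}
The following statements are likely.
\begin{itemize}
\item[(i)] The correct code is in the list. Given $\theta$, the ratio of the true to the surrogate likelihood of $(c_0,\dots,w_{t_0})$ is at most $e^\ell$.
\item[(ii)] For all $r$, $\hat s_r-s_r=\tO(\sqrt n)$. For $t_0\le r\le t$, we have $s_r\le2s_*$ and
\[
|P_r(\theta-m_r)|=\tO(1),\quad|\hat b_r|\le2\gamma\sqrt n,\quad\|W_r\|_F^2\le\Big(1-\frac{3\eps}4\Big)\frac{s_*^2}n,\quad\log\frac{d\mu_r}{d\pi_r}(\theta)\le\tO(1).
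\]
\item[(iii)] $|m_t-m_{t-1}|\le1/n$ and $n+|\theta-m_t|^2=s_*+\tO(\sqrt n)$.
\item[(iv)] $\log\frac{d\mu_t}{d\pi}(\theta)=I(n/s_*)+\tO(\sqrt n)$.
\end{itemize}
\end{lemma}

By (ii), the true posterior is within a factor $e^{\tO(1)}$ of a product measure. The next lemma shows that a weak Gaussian channel reduces this factor to a constant.

\begin{lemma}\label{lem:3}
Let $\zeta$ have independent centered coordinates bounded by $2R$, and covariance $W$. For $f\ge0$, put $K_af(w)=\Ex[f(\zeta)e^{a\zeta\cdot w-a^2|\zeta|^2/2}]$. If $|a|,|b|\le A$ and $x=2AR\le c$, then
\[
\int\frac{(K_af)^2}{K_b1}\,d\mcN(0,I_d)\le\exp\Big\{\frac12\big[(a^2-b^2)^2+CxA^2(a-b)^2\big]\|W\|_F^2\Big\}\,\|f(\zeta)\|_{1+Cx}^2 .
\]
\end{lemma}

Put $Z=\int L_\theta\,\mu_t(d\theta)$. Lemma~\ref{lem:1} gives
\[
p(Y)\,\Pb(\cd|Y,\omega)=p(Y|\theta=0)\,\frac{p(\cd,H)}{p_0(H)}\,Z .
\]
By (i) and (\ref{markov}), it is likely that $\Pb(\cd|Y,\omega)\ge e^{-C\ell}$. It therefore suffices to bound $p(\cd,H)/q_\cd(H)$ and $Z$ by $e^{C\ell}$.

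\emph{Early rounds.} Up to $w_{t_0}$, the ratio $p(\cd,\cdot)/q_\cd(\cdot)$ equals the ratio in (i) times the ratio of the surrogate to the true posterior density at $\theta$. By (\ref{markov}), it is likely to be at most $e^\ell/\eta$.

\emph{Late rounds.} Consider a later entry of $H$. Let $p_j$ and $q_j$ be its true and surrogate densities given $\cd$ and the past. We claim that the part $\tilde p_j\le p_j$ contributed by a suitable likely event satisfies $\int\tilde p_j^2/q_j\le C$. Since $\tilde p_j/p_j$ is a conditional probability of that event, it is likely to exceed $1/2$. Successive conditioning gives
\[
\Ex\prod_j\frac{p_j}{q_j}\,\1(p_j\le2\tilde p_j)\le(4C)^{2t},
\]
so the claim makes $\prod_jp_j/q_j\le e^{C\ell}$ likely.

If the entry is $c_r$, then (ii) shows that the relative error of the scale is $\tO(\gamma/\sqrt n)$. By (\ref{comp}) we can take $\tilde p_j\le2q_j$.

If the entry is $w_{r+1}$, apply the notation of Lemma~\ref{lem:3} to $\zeta=\theta-m_r$ under $\pi_r$, and take densities relative to $\mcN(0,I_d)$. Then $q_j=K_{\hat a}1$, where $\hat a=\hat a_{r+1}$. Let $a$ be $a_{r+1}$ rounded to a multiple of $1/n$. On the event in (ii), together with $c_r\le2\sqrt n$, we have
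\[
|\hat a|\le C\gamma,\qquad a-\hat a=\tO(n^{-1/2}),\qquad|a_{r+1}\phi_r-a(\theta-m_r)|=\tO(\gamma).
\]
Hence (\ref{comp}) lets us take $\tilde p_j\le C\sum_aK_af_a$. The sum has at most $n$ terms, and $f_a$ is $d\mu_r/d\pi_r$ restricted to the $\theta$ that satisfy (ii) in round $r$ and give the value $a$. We have $\sum_a\|f_a\|_1\le1$ and $f_a\le e^{\tO(1)}$. With $x=\tO(\gamma)$, H\"older's inequality gives $\sum_a\|f_a\|_{1+Cx}\le(ne^{\tO(1)})^{Cx}\le2$. The exponent in Lemma~\ref{lem:3} is $\tO(\gamma^2)$. The claim follows by the triangle inequality.

\emph{The unexplored rows.} Let $G$ be the set of $\theta$ that satisfy (ii) for $r=t$, and (iii). It is determined by $(\cd,H)$. Put $Q=(\theta-m_t)\cdot(\theta'-m_t)$ and $\beta=\gamma^2/2$. Since $P_{t-1}m_{t-1}=m_{t-1}$, on $G\times G$ we have
\begin{equation}\label{GG}
\phi_{t-1}\cdot\phi'_{t-1}=Q+\tO(1),\qquad s_{t-1}=s_*+\tO(\sqrt n).
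\end{equation}

\begin{lemma}\label{lem:4}
With probability $1-\tO(n\eta)$, we have $\theta\in G$ and $\mu\{\theta'\in G:|Q|\le\beta n\}\ge\eta$.
\end{lemma}

Let $\nu$ be the restriction of $\mu_t$ to $G$, and put $f=d\nu/d\pi_t$ and $S=(1-\eps/2)s_*^2/n$. For $0\le g\le\gamma^2$, Lemma~\ref{lem:3} with $b=0$ and $A=\sqrt g$ gives
\[
\iint e^{gQ}\,d\nu\,d\nu=\int(K_{\sqrt g}f)^2\,d\mcN(0,I_d)\le4e^{g^2S/2}.
\]
All moments of $Q$ under $\nu\otimes\nu$ are nonnegative, so the same bound holds for $-g$. Consequently $\nu\otimes\nu(|Q|>u)\le8e^{-u^2/(2S)}$ for $u\le\beta n$. By (\ref{LL}) and (\ref{GG}),
\begin{align*}
\Ex\big[Z\,\1_G(\theta)\,\mu\{\theta'\in G:|Q|\le\beta n\}\,\big|\,\cd,H\big]&=\iint_{|Q|\le\beta n}\Ex_0[L_\theta L_{\theta'}]\,d\nu\,d\nu\\
&\le C\iint_{|Q|\le\beta n}e^{(1-\eps/4)Q^2/(2S)}\,d\nu\,d\nu\le C .
\end{align*}
Lemma~\ref{lem:4} and Markov's inequality now give $Z\le C\eta^{-2}$ with probability $1-\tO(n\eta)$.
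\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $p(z)$ be the density of $Y$ given that $\theta$ has prefix $z$. Condition (\ref{A}) is preserved when factors of $\pi$ are replaced by $\delta_0$. Thus Proposition~\ref{prop} compares $p(\theta_{\le j})$ with $q(\theta_{\le j})$ for every $j$. Moreover,
\[
\Ex\,\frac{p(\theta_{\le j})}{p(\theta_{<j})}\le\Ex\int\sup_{|\theta_j|\le R}p(Y|\theta)\,dy\le1+R .
\]
Call $\theta$ good if $p(\theta_{\le j})\le K\min\{q(\theta_{\le j}),q(\theta_{<j})\}$ for all $j$. For a suitable $K=e^{C\ell}$, it is good with probability at least $1-e^{-6\ell}$.

The walk $\mathsf P$ is reversible with respect to the measure equal to $q(z)\pi(dz)$ on each level. By (\ref{markov}), the total mass $V$ of this measure is likely to be at most $Kp(Y)$. The density $f$ of the stopped walk solves $f+N(f-\mathsf Pf)=\1_\varnothing/q(\varnothing)$. By the maximum principle, $g=f/f(\varnothing)$ takes values in $[0,1]$, and so $f(\varnothing)\ge1/V$. Multiplying the equation by $f$ and integrating, we get
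\[
\frac12\sum_{j=1}^d\int\min\{q(\theta_{\le j}),q(\theta_{<j})\}\big(g(\theta_{\le j})-g(\theta_{<j})\big)^2\pi(d\theta)\le\frac VN .
\]
The Cauchy--Schwarz inequality along the path from $\varnothing$ to $\theta$ then gives $\int_{\rm good}(1-g)^2d\mu_Y\le2dK^2/N$. For $N=2dK^2e^{4\ell}$ we obtain $\Ex[1-\mu_Y(g)]\le2e^{-2\ell}$.

The output has law $g\mu_Y/\mu_Y(g)$, whose distance from $\mu_Y$ is at most $1-\mu_Y(g)$. Each attempt succeeds with probability $f(\varnothing)p(Y)\mu_Y(g)\ge\mu_Y(g)/K$. Aborting after $e^{C\ell}$ steps therefore leaves the error below $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
The constant $\alpha_*$ comes from the following calculation.

\begin{lemma}\label{lem:5}
For the prior (\ref{prior}) and $L=\log(d/k)$, we have $T^2|M'(T)|\le k(\alpha_*L+C\sqrt{L+1})$ for all $T>0$. At $T=2L$, the ratio $T^2|M'(T)|/(kL)$ tends to $\alpha_*$ as $L\to\infty$.
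\end{lemma}

After rescaling to $\sigma^2=n$, the slab is $\mcN(0,\lambda)$, where $\lambda$ is the original value of $n/\sigma^2$. The quantity $\sup_TT^2|M'(T)|$ is scale invariant. By (\ref{size}) and Lemma~\ref{lem:5}, it is at most $(1-c)n$. Integration from $T$ to $\infty$ gives the same bound for $TM(T)$.

Suppose that $\lambda\le\ell^{20}$, and condition each coordinate on $|\theta_i|\le\ell\sqrt\lambda$. This changes the law of $(\theta,Y)$ by at most $2de^{-\ell^2/2}$ in total variation. It changes each $W_{ii}(T)$ by at most $C$ times the posterior mean of $\theta_i^2\1(|\theta_i|>\ell\sqrt\lambda)$. By the Cauchy--Schwarz inequality, $M$ and $M'$ change by at most $n^{-2}$, uniformly in $T$. Hence the truncated prior satisfies (\ref{A}) with $\kappa=11$ and a smaller $\eps$, and Theorem~\ref{thm:2} applies. The case $\lambda>\ell^{20}$ is deduced from this one in Appendix~\ref{app:small}.
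\end{proof}

\section{Lower bound}

Fix $\alpha,\rho>0$. Let $d\to\infty$ with $k=\rho d$, $n=\lfloor\alpha k\log(d/k)\rfloor$ and $\sigma^2=v_dd$, under the prior (\ref{prior}). If $\alpha>\alpha_*$ and $\rho$ is small, Theorem~\ref{thm:1} applies to every sequence $v_d$.

Call a sequence of estimators $f(X,y,U)\in\RR^n$ of $X\theta$, with random seed $U$, \emph{stable} if
\[
\lim_{u\downarrow0}\ \limsup_{d\to\infty}\ d^{-2}\,\Ex\big|f(X,y+\sqrt{ud}\,\xi',U)-f(X,y,U)\big|^2=0,
\]
where $\xi'$ is an independent standard Gaussian vector. A sampler is stable if $X$ times its output is stable. Neither the running time nor the dependence on $X$ is restricted. Every estimator that is uniformly Lipschitz in $y$ is stable; an example is least squares with any convex penalty.

\begin{theorem}\label{thm:3}
Let $0<\alpha<\alpha_*$ and let $\rho$ be small enough. There are $c_*>0$ and a sequence $v_d$ with a positive finite limit such that every stable estimator satisfies
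\[
\liminf_{d\to\infty}\ d^{-2}\,\Ex|f-X\widehat\theta|^2\ge c_* .
\]
At these noise levels, no stable sampler has error tending to zero.
\end{theorem}

\begin{proof}
Put $\Delta=\alpha\rho\log(1/\rho)$ and $\psi(T)=I(T)/d-(\Delta/2)\log T$, which does not depend on $d$. We use the replica formula of \cite{BKMMZ} for the Gaussian channel; see also \cite{RP}. It states that, for $\sigma^2=vd$, the mutual information between $\theta$ and $Y$, divided by $d$, converges to
\[
\min_{T>0}\big\{\psi(T)+vT/2\big\}-\frac\Delta2\big(1+\log(v/\Delta)\big).
\]
The minimizers $T(v)$ are non-increasing in $v$ and unique outside a countable set. The mutual information is concave in $\sigma^{-2}$, with derivative $\frac12\Ex|X(\theta-\widehat\theta)|^2$. Outside a countable set of $v$, the Bayes risk therefore satisfies
\[
d^{-2}\,\Ex|X(\theta-\widehat\theta)|^2\to r(v)=\Delta v-v^2T(v).
\]

For small $\rho$, Lemma~\ref{lem:5} gives $\psi''(T_0)<0$ at $T_0=2\log(1/\rho)$. Hence no point near $T_0$ is a minimizer for any $v$. Stationarity gives $T(v)\le\Delta/v$, which tends to zero as $v\to\infty$. Also $I(T)/d\le\log2+(\rho/2)\log(1+T)$ and $\Delta>\rho$. Thus $\psi(T)\to-\infty$ as $T\to\infty$, and $T(v)\to\infty$ as $v\to0$. It follows that $T(v)$ jumps over $T_0$ at some $v_c\in(0,\infty)$. The one-sided limits of $r$ at $v_c$ satisfy $r_-<r_+$.

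Let $v_d\uparrow v_c$ so slowly that the normalized Bayes risk tends to $r_-$. For every $u>0$, the normalized risk of $f(X,y+\sqrt{ud}\,\xi',U)$ has lower limit at least $r_+$. By stability, the same is true of $f(X,y,U)$. Orthogonality gives the first claim, with $c_*=r_+-r_-$.

If a stable sampler had vanishing error, we could project $X$ times its output onto a ball of radius $Cd$ and average $j$ independent copies. The result is a stable estimator with $\limsup d^{-2}\Ex|f-X\widehat\theta|^2=O(1/j)$, which is impossible for large $j$.
\end{proof}

\section{Discussion and outlook}

With Gaussian design, the whole spike-and-slab posterior can be sampled in polynomial time from the same order of observations as the Lasso needs for a point estimate. The result has the following limits.
\begin{itemize}
\item It addresses the computational question of \cite{DIT} in the linear case, for Bayesian weights, and on average over the prior. Fixed signals and the dependent features of a general compound model are not covered.
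\item Theorem~\ref{thm:3} concerns stable algorithms and small fixed $k/d$. It is evidence, and not a proof, that $\alpha_*$ is the threshold for all polynomial-time algorithms.
\item The term $\ell^{C_0}$ in (\ref{size}) dominates when $k$ is a small power of $\log d$, and there the bound of \cite{K26} can be better. The exponent of the running time depends on $\eps$ and was not optimized.
\end{itemize}
It would be interesting to know whether a Metropolis chain on sparsity patterns, such as the one proposed in \cite{DIT}, also converges in polynomial time down to $\alpha_*$.

\appendix
\section*{Appendix}

\section{Proof of Lemma~\ref{lem:1}}

Fix $\theta$. Given $y$, the rows of $X$ are independent $\mcN(y_i\theta/s_0,I_d-\theta\theta^\top/s_0)$. After a rotation, the row $u_1^\top X$ has mean $a_1\theta$ and the other $n-1$ rows are centered.

Suppose that, after $w_r$ is computed, the $n-r$ unexplored rows are independent, with density proportional to $\exp\{-|x|^2/2-(x\cdot\phi_{r-1})^2/(2n)\}$ on the kernel of $P_{r-1}$. Then $z=x\cdot v_r$ has variance $1-b_r^2/s_{r-1}=s_r/s_{r-1}$. Given $z$, the rest of the row is $\mcN(-b_rz\phi_r/s_r,\,I_d-P_r-\phi_r\phi_r^\top/s_r)$. The vector of the $n-r$ values of $z$ is $-c_ru_{r+1}$. Rotating it onto a single row gives the laws of $c_r$ and $w_{r+1}$, and restores the induction hypothesis. The remaining randomness consists of the directions $u_r$, which are conditionally uniform, and of the unused parts of $\omega$.

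For one row, the density relative to $\theta=0$ is $\sqrt{s/n}\,e^{-(x\cdot\phi)^2/(2n)}$. A two-dimensional Gaussian integral gives (\ref{LL}). \qed

\section{Proof of Lemma~\ref{lem:2}}

Since $|M'|\le R^2M$, we have $\Ex|\theta|^2=M(0)\le eM(R^{-2})=\tO(n)$. Thus $M$ and $M'$ are $\tO(n)$. It is likely that $s_0=\tO(n)$ and that $c_r^2=(1+\tO(n^{-1/2}))\,ns_r/s_{r-1}$ for all $r$.

\emph{Step 1: an oracle.} Keep the same vectors $v_r$. Define a second surrogate model (\ref{sur}), marked by $\circ$, which uses the rounded true values in all rounds:
\[
s_0^\circ=\tau\lfloor s_0/\tau\rfloor,\qquad b_r^\circ=\tau\lfloor b_r/\tau\rfloor,\qquad z_r^\circ=\sum_{i=1}^rb_i^\circ v_i .
\]
It coincides with the first surrogate up to $w_{t_0}$. The \emph{advice} $(s_0^\circ,b_1^\circ,\dots,b_t^\circ)$ takes at most $e^{C\ell^2}$ values. We have $s_r^\circ-s_r=\tO(\tau\sqrt n)$ and $a_r^\circ-a_r=\tO(\tau/\sqrt n)$. So (\ref{comp}) applies with $|D|$ and $|x|\sqrt n$ of order $\tO(\tau)$, and each round multiplies the likelihood ratio given $\theta$ by at most $\ell^C$. This proves the second part of (i).

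Summing over the advice yields the following principle. If an event has probability at most $e^{-\ell^3}$ in the surrogate model with each fixed advice, then its complement is likely in the true model.

Let $T_r=\sum_{j\le r}(a_j^\circ)^2$. For $r\ge1$ we have $a_{r+1}^2=(1+\tO(n^{-1/2}))(n/s_r-n/s_{r-1})$, and so
\begin{equation}\label{Tr}
T_r=n/s_{r-1}+\tO(n^{-1/2})\le2 .
\end{equation}
We claim that the following bounds, with some $\ell\le\Lambda=\tO(1)$, are likely for all $r$:
\begin{align}
|P_r(\theta-m_r^\circ)|&\le\Lambda,&|\theta-m_r^\circ|^2&=M(T_r)+\tO(\sqrt n),\label{O1}\\
\|W_r^\circ\|_F^2&=|M'(T_r)|+\tO(\sqrt n),&\log\frac{d\pi_r^\circ}{d\pi}(\theta)&=I(T_r)+\tO(\sqrt n).\label{O2}
\end{align}
By the principle, we may work in a surrogate model with fixed advice, on the event $T_r\le2$. There $\theta$ has conditional law $\pi_r^\circ$, and $v_1,\dots,v_r$ are functions of the past. Hoeffding's inequality gives the first bound.

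For the others, note that $a_j^\circ$ is determined before $w_j$. Inserting Brownian bridges, we can therefore realize $\pi_r^\circ$ as the posterior given $T\theta+B(T)$, evaluated at $T=T_r$, with $B$ independent of $\theta$. Write $m(T)$ for the mean of this posterior. For fixed $T$, both $|\theta-m(T)|^2$ and $\|W(T)\|_F^2$ are sums of independent nonnegative terms of size $\tO(1)$, with total mean $\tO(n)$. Bernstein's inequality gives deviations $\tO(\sqrt n)$ outside probability $e^{-\ell^4}$. The posterior moments are Lipschitz in $(T,B(T))$, with constants polynomial in $dR$. A grid of mesh $e^{-C\ell}$ thus makes the bounds uniform on $[0,2]$. Finally, by It\^o's formula, the logarithm of the posterior density at $\theta$ is
\[
\int_0^T(\theta-m(u))\cdot dB(u)+\frac12\int_0^T|\theta-m(u)|^2du .
\]
The martingale has quadratic variation $\tO(n)$, which gives the last bound.

\emph{Step 2: convergence.} Whenever $|m_r-m_r^\circ|=\tO(1)$, the identity $P_rm_r=m_r$, (\ref{Tr}) and (\ref{O1}) give
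\begin{equation}\label{SE}
s_r=n+|\theta-m_r|^2-|P_r(\theta-m_r)|^2=F(s_{r-1})+\tO(\sqrt n).
\end{equation}
For $r\le t_0$ we have $m_r=m_r^\circ$. In particular $|b_r-v_r\cdot m_r|\le\Lambda$, which puts the correct code in the list. For $C_3$ large, (\ref{SE}) shows that $s_{t_0-1}$ and $s_{t_0}$ are within $\gamma^2n$ of $s_*$. Hence $|\hat b_{t_0}|\le2\gamma\sqrt n$. By (\ref{A}) and (\ref{O2}), the matrix $W=W_{t_0}$ satisfies
\begin{equation}\label{W}
\|W\|_F^2\le(1-\eps+o(1))\,s_*^2/n .
\end{equation}

\emph{Step 3: the algorithm tracks the oracle.} Given $\theta$ and the past, $g_j=w_{j+1}-a_{j+1}\phi_j$ is centered Gaussian with covariance at most $I_d$. For $j\ge t_0$, the following bounds are therefore likely:
\[
|g_j|_\infty=\tO(1),\qquad|Wg_j|\le\|W\|_F+\tO(1),\qquad v_i\cdot Wg_j=\tO(1)\ \ (i\le j),
\]
and $Wg_i\cdot Wg_j=\tO(\sqrt n)$ for $t_0\le i<j$. By (\ref{W}), the matrix with columns $(\sqrt n/s_*)Wg_j$ has operator norm at most $1-\eps/4$. Define
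\[
e_j=b_j-\hat b_j,\qquad E_r=\Big(\sum_{j=t_0}^re_j^2\Big)^{1/2},\qquad\Gamma_r=\frac{\sqrt n}{s_*}\sum_{j=t_0}^re_jWg_j,\qquad\Lambda'=\frac{8\sqrt t\Lambda}\eps .
\]
Thus $|\Gamma_r|\le(1-\eps/4)E_r$. We prove by induction that
\begin{equation}\label{ind}
E_r\le\Lambda',\qquad|m_r^\circ-m_r|\le\Lambda',\qquad|\hat b_r|\le2\gamma\sqrt n\,(1-\eps/4)^{r-t_0}.
\end{equation}
This holds for $r=t_0$. Assume it up to $r$, and let $t_0\le j\le r$. Then $s_j=s_*(1+O(\gamma^2))$ and $\hat s_j-s_j=\tO(\sqrt n)$. The numbers $a_{j+1},\hat a_{j+1},a_{j+1}^\circ$ are $O(\gamma)$. Both $|z_j^\circ-m_j|$ and $|w_{j+1}|_\infty$ are $\tO(1)$, and
\begin{equation}\label{aa}
a_{j+1}^\circ-\hat a_{j+1}=\frac{\sqrt n}{s_*}\big(e_j+O(\tau)+\tO(\gamma)\big),\qquad Ww_{j+1}=Wg_j+\tO(\gamma\sqrt n).
\end{equation}

The $i$th marginals of $\pi_{r+1}$ and $\pi_{r+1}^\circ$ are obtained from that of $\pi_{t_0}$ by tilting with functions $e^{\psi_i}$ and $e^{\psi_i^\circ}$. On $[-R,R]$, the derivatives of $\psi_i$ and $\psi_i^\circ$ are $\tO(\gamma)$. These marginals, and all intermediate tilts, therefore have variance $(1+\tO(\gamma))W_{ii}$. The derivative of $\psi_i^\circ-\psi_i$ at $x$ is
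\[
\sum_{j=t_0}^r\Big[(a_{j+1}^\circ-\hat a_{j+1})w_{j+1,i}-\big((a_{j+1}^\circ)^2-\hat a_{j+1}^2\big)(x-m_{j,i})+(a_{j+1}^\circ)^2(z_j^\circ-m_j)_i\Big].
\]
For any law on $[-R,R]$, the covariance of $x$ and $h(x)$ equals the variance of $x$ times a value of $h'$. Apply this along the interpolation between the two tilts. After multiplication by $W$, the last two terms in brackets have Euclidean norm $\tO(\gamma)$. With (\ref{aa}), we obtain
\begin{equation}\label{lin}
|m_{r+1}^\circ-m_{r+1}-\Gamma_r|\le1 .
\end{equation}
This gives the second inequality of (\ref{ind}) for $r+1$.

For $t_0\le i\le r+1$, we have $e_i=v_i\cdot(\theta-m_i^\circ)+v_i\cdot(m_i^\circ-m_i)$. Also $v_i\cdot(\Gamma_r-\Gamma_{i-1})=\tO(n^{-1/2})$. By (\ref{O1}), and by (\ref{lin}) in round $i$, it follows that $|e_i-v_i\cdot\Gamma_r|\le2\Lambda$. Since the $v_i$ are orthonormal,
\[
E_{r+1}\le|\Gamma_r|+2\sqrt t\Lambda\le\Lambda' .
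\]
Finally, $\hat b_{r+1}=v_{r+1}\cdot(m_{r+1}-m_r)$. The same interpolation between $\pi_r$ and $\pi_{r+1}$ gives
\[
|m_{r+1}-m_r|\le|\hat a_{r+1}|\big(\|W\|_F+\tO(\gamma\sqrt n)\big)\le(1-\eps/4)|\hat b_r| .
\]
This closes the induction. Now (\ref{SE}) holds in all rounds. By the choice of $t$, we obtain (iii), as well as all of (ii) except the bound on the density.

\emph{Step 4: densities.} In the late rounds of the algorithm, (\ref{comp}) applies with $|D|$ and $|x|\sqrt n$ of order $\tO(1)$. So the ratio of the true to the surrogate likelihood given $\theta$ is at most $e^{\tO(1)}$. By Bayes' formula, $d\mu_r/d\pi_r(\theta)$ is this ratio times $q_\cd(\cdot)/p(\cd,\cdot)$, evaluated at the past of the transcript. By (\ref{markov}), the last factor is likely to be at most $e^{C\ell^2}$. This completes (ii).

Let $\mu_t^\circ$ be the true law of $\theta$ given $H$ and the advice. The same argument bounds $d\mu_t^\circ/d\pi_t^\circ(\theta)$ above by $e^{\tO(1)}$, and (\ref{markov}) bounds it below by $\eta$. Also $d\mu_t^\circ/d\mu_t(\theta)$ is the reciprocal of the conditional probability of the advice, and so is likely to lie in $[1,e^{C\ell^2}]$. Now (iv) follows from (\ref{Tr}) and (\ref{O2}). \qed

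\section{Proof of Lemma~\ref{lem:3}}

The claim bounds the norm of the positive operator $f\mapsto K_af/K_b1$ from $L^{1+Cx}$ to $L^2(K_b1\cdot\mcN(0,I_d))$. Since $1+Cx\le2$, Minkowski's integral inequality shows that such bounds multiply under tensor products. So we may take $d=1$ and $\Ex f=1$.

By Jensen's inequality, $K_b1\ge e^{-x^2/2}$. The Hermite expansion gives
\[
\int\frac{(K_af)^2}{K_b1}=1+\int\frac{(K_af-K_b1)^2}{K_b1}\le1+e^{x^2/2}\sum_{r\ge1}\frac{(U_r+V_r)^2}{r!},
\]
where $U_r=(a^r-b^r)\Ex\zeta^r$ and $V_r=a^r\Ex[(f-1)\zeta^r]$. We have $U_1=0$, $U_2=(a^2-b^2)W$, and $|U_r|\le r|a-b|Ax^{r-2}W$ for $r\ge2$. Also $|V_r|\le x^r\|f-1\|_1$. Using $(U+V)^2\le(1+x)U^2+(1+1/x)V^2$, we bound the right-hand side by
\[
1+\tfrac12\big[(a^2-b^2)^2+CxA^2(a-b)^2\big]W^2+Cx\|f-1\|_1^2 .
\]
For $0<u\le1$, the inequalities of Jensen and Pinsker give $\log\|f\|_{1+u}^2\ge u\,\Ex[f\log f]\ge u\|f-1\|_1^2/2$. Take $u=2Cx$. \qed

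\section{Proof of Lemma~\ref{lem:4}}\label{app:overlap}

Write $\zeta=\theta-m_t$ and $\zeta'=\theta'-m_t$. On $G$ we have $|\zeta|^2\le s_*$.

\emph{Negative overlaps.} Let $G'$ be the set of $\theta\in G$ with $\mu\{\theta'\in G:Q\ge-\beta n\}\le2\eta$, and put $J=\lceil1/(\eps\beta)\rceil$. If $\mu(G')>2J\eta$, we can choose greedily $J+1$ points of $G'$ whose pairwise overlaps $Q$ are below $-\beta n$. The sum of their vectors $\zeta$ would then have negative squared norm. Hence $\theta\in G\setminus G'$ is likely. It remains to bound the probability of
\[
\mathcal E=\big\{\theta\in G,\ \ \mu\{\theta'\in G:Q>\beta n\}\ge\eta\big\}.
\]
We show that, on $\mathcal E$, further observations would carry too little information.

\emph{Total information.} Append independent rows with the same $\theta$ and the same noise variance $n$, up to $N_1=\lceil n\beta^{-5}\rceil$ rows. Let $Y_N$ consist of the first $N$ rows, and put $\iota_N=\log(p(Y_N|\theta)/p(Y_N))$. Let $s(N)$ solve $s=n+M(N/s)$, and define
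\[
\Psi(N)=I\Big(\frac N{s(N)}\Big)+\frac N2\Big(\log\frac{s(N)}n-1+\frac n{s(N)}\Big).
\]
Differentiation and (\ref{A}) give $\Psi'(N)=\frac12\log(s(N)/n)$ and $|\Psi''(N)|\le1/(\eps n)$.

For $n\le N\le N_1$, rescaling by $\sqrt{N/n}$ gives a model that satisfies (\ref{A}) with a larger $\kappa$. Lemmas~\ref{lem:1} and~\ref{lem:2} apply to it, with its own exploration and its own $Z=Z_N$. By Bayes' formula,
\[
\iota_N=\log\frac{d\mu_t}{d\pi}(\theta)+\log L_\theta-\log Z_N+\log\Pb(\cd|Y_N,\omega).
\]
Part (iv) of Lemma~\ref{lem:2} evaluates the first term. By a chi-square tail bound, $\log L_\theta$ is within $\tO(\sqrt n)$ of the second term of $\Psi(N)$. So it is likely that
\[
\iota_N=\Psi(N)-\log Z_N+\tO(\sqrt n).
\]
By (\ref{markov}), $Z_n\ge\eta$ is likely. For an upper bound on $Z_N$, note that $(s(N)-n)/s(N)\le n/N$. By (\ref{LL}) and (\ref{GG}), the quantity $Z_G=\int_GL_\theta\,d\mu_t$ satisfies
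\[
\Ex[Z_G\1_G(\theta)|\cd,H]=\Ex_0Z_G^2\le\exp\{Cn^2/N+\tO(1)\}.
\]
Moreover, $Z_G/Z_N=\mu(G)\ge1/2$ is likely. Taking $N=N_1$, we conclude that the following bound is likely:
\begin{equation}\label{area}
\iota_{N_1}-\iota_n\ge\Psi(N_1)-\Psi(n)-C\beta^5n-\tO(\sqrt n).
\end{equation}

\emph{Increments.} Let $(X',y')$ be the $\Delta\le n$ rows that follow $Y_N$. By (\ref{markov}), it is likely that $p(y'|Y_N,X')\ge e^{-C\ell}r(y')$, for any prescribed sub-probability density $r$ that depends on $(\cd,Y_N,\omega,X')$. Take $r=\mcN(X'm_t,s(N)I_\Delta)$, with $m_t$ computed from $Y_N$. Part (iii) of Lemma~\ref{lem:2} and chi-square tail bounds give
\begin{equation}\label{inc}
\iota_{N+\Delta}-\iota_N\le\frac\Delta2\log\frac{s(N)}n+\tO(\sqrt n)\le\Psi(N+\Delta)-\Psi(N)+\frac{\Delta^2}{\eps n}+\tO(\sqrt n).
\end{equation}

For $N=n$, take instead
\[
r=\int_G\mcN\big(X'(m_t+\beta n\zeta'/s_*),\,s_*I_\Delta\big)\,\mu(d\theta').
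\]
If $\theta,\theta'\in G$ and $Q>\beta n$, then $|\zeta-\beta n\zeta'/s_*|^2\le|\zeta|^2-\eps^2\beta^2s_*$. On $\mathcal E$, such $\theta'$ have mass at least $\eta$. By Fubini's theorem, it is likely that the chi-square bound for the residual holds for at least half of this mass. So, on $\mathcal E$, we may subtract $\Delta\eps^2\beta^2/2$ from the bound (\ref{inc}).

Use this improvement for a first block of size $\lfloor\eps^3\beta^2n/4\rfloor$. Cover the remaining rows by $\tO(n^{1/4})$ blocks of size at most $n^{3/4}$. On $\mathcal E$, outside an event of probability $\tO(n\eta)$, we get
\[
\iota_{N_1}-\iota_n\le\Psi(N_1)-\Psi(n)-c\beta^4n+\tO(n^{3/4}).
\]
This contradicts (\ref{area}), and so $\Pb(\mathcal E)=\tO(n\eta)$. \qed

\section{Proof of Lemma~\ref{lem:5}}

Let $z=\sqrt T\theta_1+\mcN(0,1)$ and $g=T/(1+T)$. Let $f$ and $\varphi$ be the densities of $\mcN(0,1+T)$ and $\mcN(0,1)$. The posterior probability that $\theta_1\ne0$ is $P=1/(1+e^{-x})$, where
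\[
x=gz^2/2-L',\qquad L'=\log(d/k-1)+\tfrac12\log(1+T).
\]
The density of $z$ is $kf/(dP)$, and $T\Var(\theta_1|z)=P(1-P)g^2z^2+Pg$. By Minkowski's inequality, $J\le T^2|M'(T)|/k\le(\sqrt J+1)^2$, where
\[
J=\int P(1-P)^2g^4z^4f(z)\,dz=g^2\int_{-L'}^\infty2u\varphi(u)\cdot2(x+L')P(1-P)^2dx,\qquad u^2=\frac{2(x+L')}T .
\]
The weight $2P(1-P)^2$ is a probability density in $x$ with exponential tails, and $\max_u2u\varphi(u)=2\varphi(1)=\alpha_*$. For $T\le(L+2)^3$, this gives $J\le\alpha_*L+C\log(L+2)$. For larger $T$, the bound $2u\varphi(u)\le u$ gives $J\le C(L+\log T)^{3/2}/\sqrt T\le C$. If $T=2L\to\infty$, then $u\to1$ for each fixed $x$, and $J/L\to\alpha_*$ by dominated convergence. \qed

\section{Proof of Theorem~\ref{thm:1} for small noise}\label{app:small}

Here $\sigma^2=n$, and the slab variance is $\lambda>\lambda_0=\ell^{20}$. Put $K=\lceil Cn\lambda_0^{-1/3}\rceil$. It is likely that $\theta$ has at most $k_1=2k+C\ell$ non-zero entries, and that at most $K/2$ of them satisfy $\theta_i^2\le\lambda\lambda_0^{-2/3}$. All statements below hold outside an event of probability $\delta/4$.

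\emph{Step 1: an estimate in sup norm.} Split the rows into three blocks, the last two of size $n_2=\lfloor c\eps n\rfloor$. For $C_0$ large, the first block satisfies (\ref{size}) with $\eps/2$ and $\delta/10$, and $4k_1\le n_2$.

Add noise to the first block to raise its noise variance to $n\lambda/\lambda_0$. The case already proved gives a posterior sample $\theta'$ for this block, with error $\delta/10$. An exact sample has the same joint law with the data as $\theta$. Hence $\theta'$ is also $k_1$-sparse, and $|X_1(\theta-\theta')|^2\le Cn^2\lambda/\lambda_0$.

We claim that $|X_1u|\ge c\sqrt n\,|u|$ for all $2k_1$-sparse $u$. There are at most $e^{Cn}$ supports, and $X_1$ has norm at most $C\sqrt n$ on each. For a fixed unit vector $u$, we have $\Pb(|X_1u|\le2c\sqrt n)\le(Cc)^{n_1}$, where $n_1\ge n/2$ is the size of the block. A union bound over nets of size $(C/c)^{n_1/2}$ proves the claim for small $c$. Thus $|\theta-\theta'|^2\le Cn\lambda/\lambda_0$, and $\theta$ has at most $K$ non-zero entries outside $S_1=\supp\theta'$.

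In the second block, project orthogonally to the columns indexed by $S_1$. This leaves a $K$-sparse problem with at least $n_2/2$ independent Gaussian rows. Its normalized design has restricted isometry constant of order $4K$ at most $0.1$. Under this condition, $O(K)$ iterations of CoSaMP \cite{NT} estimate the vector within a constant times the norm of the normalized noise, that is, within $C\sqrt n$. Then fit the coordinates in $S_1$ by least squares. The components of the other columns along the span of the $S_1$-columns are independent of the projected data, so the resulting estimate satisfies $|\theta''-\theta|\le C\sqrt n$.

With the third block, form $\tilde\theta=\theta''+X_3^\top(y_3-X_3\theta'')/n_2$. Bernstein's inequality gives $|\tilde\theta-\theta|_\infty\le C\sqrt\ell\le\ell$.

\emph{Step 2: a measure on small sets.} Put $S=\{i:|\tilde\theta_i|>\ell\}$ and $R=2\ell$. Then $S\subseteq\supp\theta$. Outside $S$, the vector $\theta$ has at most $K$ non-zero entries, all bounded by $R$. The set of vectors with these properties contains $\theta$ with probability at least $1-\delta/4$, so it suffices to sample $\mu_Y$ conditioned on this set.

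Integrate out the Gaussian vector $\theta_S$, which can be drawn at the end. With $A=(nI_n+\lambda X_SX_S^\top)^{-1}$, put
\[
h=X_{S^c}^\top Ay,\qquad\Sigma=\lambda^{-1}I+X_{S^c}^\top AX_{S^c}.
\]
A support $J\subseteq S^c$ with $|J|\le K$ then has weight equal to an explicit function of $|J|$ times
\[
f(J)=\int_{[-R,R]^J}\exp\big(h_J\cdot a-a^\top\Sigma_{JJ}a/2\big)\,da .
\]
Since $AX_S$ has norm at most $(n\lambda)^{-1/2}$, the norm $|h|$ is polynomial in $dn$.

We claim that all principal submatrices of $\Sigma$ of order $2K$ are within $\Delta=C\sqrt{K\ell/n}$ of $gI$ in operator norm, for a common $g\in[1/2,2]$. First replace $S$ by its subset $S_0=\{i:|\theta_i|>R\}$. Given $\theta$, the other columns are independent of the corresponding $A$, which satisfies $0\preceq nA\preceq I_n$ and ${\rm tr}(nA)\ge n/2$. Bernstein's inequality and a net give the claim for order $3K$, with $g=\lambda^{-1}+{\rm tr}A$. Passing from $S_0$ to $S$ is a Schur complement on at most $K$ indices, which changes the submatrices by $O(\Delta^2)$. Note that $R^2\Delta=o(1)$.

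\emph{Step 3: mixing.} We use the following consequence of Oppenheim's theorem \cite{Op}, due to Alev and Lau \cite{AL}. Let $f>0$ be a weight on sets of size $j$. Suppose that, for every $J$ of size $j-2$, the random walk on the complete graph with edge weights $f(J\cup\{i,i'\})$ has second eigenvalue at most $1/j$. Then the walk that deletes a uniform element and resamples it has spectral gap at least $j^{-2}$.

Fix such a $J$, with $j\le K$, and let $a$ have density proportional to the integrand of $f(J)$. This law is strongly log-concave, with Poincar\'e constant at most $4$. For $i\notin J$, put
\[
Z_i(a)=\int_{-R}^R\exp\big((h_i-\Sigma_{iJ}a)x-\Sigma_{ii}x^2/2\big)\,dx,\qquad z_i=Z_i/\Ex Z_i .
\]
Given $a$, draw independent $x_i$ with densities proportional to these integrands. The edge weights are proportional to $p_ip_{i'}\Omega_{ii'}$, where $p$ is the probability vector proportional to $(\Ex Z_i)$, $\Omega_{ii}=0$, and
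\[
\Omega_{ii'}=\Ex\big[z_iz_{i'}\exp(-x_ix_{i'}\Sigma_{ii'})\big],\qquad i\ne i' .
\]
We have $\nabla z_i=-z_i\Ex[x_i|a]\,\Sigma_{Ji}$. The Poincar\'e inequality gives $\Var z_i=o(1)$, and hence $\Omega_{ii'}\ge1/2$.

Put $\|u\|_*=|u|+|u|_1/\sqrt K$. Sorting the entries of $u$ splits it into $K$-sparse vectors whose norms sum to at most $\|u\|_*$. Therefore $|\Sigma_{J,J^c}u|\le\Delta\|u\|_*$, and a second use of the Poincar\'e inequality gives
\[
\Var\Big(\sum_iu_iz_i\Big)\le CR^2\Delta^2\|u\|_*^2 .
\]
The matrix with off-diagonal entries $\exp(-x_ix_{i'}\Sigma_{ii'})-1$ and zero diagonal has norm at most $CR^2\Delta$ on sets of size $2K$. Indeed, its linear part has norm at most $2R^2\Delta$, and the rest has absolute row sums at most $R^4\Delta^2$. Its quadratic form is thus at most $CR^2\Delta\|\cdot\|_*^2$. Using $1\le\Ex z_i^2\le2$, we obtain
\[
u^\top\Omega u\le\Big(\sum_iu_i\Big)^2-|u|^2+o(1)\|u\|_*^2 .
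\]

Let $u_i=p_i\varphi_i$ with $\sum_iu_i=0$, and let $i_0$ maximize $p_i$. For $i\ne i_0$, the weighted degree $D_i=p_i\sum_{i'}p_{i'}\Omega_{ii'}$ is at least $p_i/4$. Hence
\[
u^\top\Omega u\le\frac{o(1)}K|u|_1^2\le\frac{o(1)}K\Big(2\sum_{i\ne i_0}|u_i|\Big)^2\le\frac1K\sum_iD_i\varphi_i^2 .
\]
By the Courant--Fischer theorem, the second eigenvalue is at most $1/K$.

For each $j\le K$, the walk therefore mixes in polynomial time, because $|\log f|$ is polynomially bounded. The same holds after conditioning on the presence of any given elements. The reduction of counting to sampling \cite{JVV} then gives the total weight of each size $j$ to inverse polynomial relative accuracy. The log-concave integrals $f(J)$ can be computed to such accuracy, and their integrands sampled, in polynomial time \cite{LV}. Drawing in turn $j$, $J$, $a$ and $\theta_S$ completes the proof. \qed

\end{document}
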